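\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\cLO}{c_{\mathrm{LO}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Harmonic Balls and Lieb--Oxford Constants]{Harmonic Balls and Lieb--Oxford Constants for the Planar Electron Gas and for Riesz and Yukawa Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal Lieb--Oxford constant for electrons in a plane lies between $1.9605$ and $1.962$. The value $1.96$ was conjectured in 2009, while the available upper bound was about $481$. More generally, we show that the ion-sphere formula bounds the indirect energy from below for every density, for the Yukawa kernel and for the Riesz $s$-kernels with $d-2\le s<d$, $s>0$, in all dimensions $d\ge2$. The proof cuts a harmonic ball out of a nonuniform background around each particle and applies the mean value inequality. The energies of these balls are controlled by a sharp inequality of Suita type for the operator $-\Delta+1$.
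\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X=(x_1,\dots,x_N)$ be a random configuration of points in $\R^d$, $d\ge 2$, with density $\rho\in L^1(\R^d)$. This means that $\E\sum_i f(x_i)=\int f\rho$ for all Borel $f\ge0$. The positions of the particles in any $N$-body quantum state are an example. For an even kernel $W\ge0$, set
$$
E_W(X):=\sum_{i<j}W(x_i-x_j),\qquad D_W(\rho):=\frac12\iint W(x-y)\rho(x)\rho(y)\,dx\,dy .
$$
The difference $\E E_W(X)-D_W(\rho)$ is the \emph{indirect energy}. For the Riesz kernel $|x|^{-s}$, $0<s<d$, we write $E_s$ and $D_s$. The \emph{Lieb--Oxford constant} $\cLO(s,d)$ is the least $C$ such that
\begin{equation}\label{eq:LO}
D_s(\rho)\le \E E_s(X)+C\int_{\R^d}\rho^{1+s/d}
\end{equation}
for all $N$ and all $X$. It is finite, by Lieb \cite{Lie79} and Lieb and Oxford \cite{LO81} for $(s,d)=(1,3)$, and by a maximal function argument in general \cite{LNP16}. Its numerical value is used as a constraint in the design of density functionals; see the survey \cite{LLSsurvey}. Optimizers at fixed $N$ were recently studied in \cite{DL26,Ros26}.

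Crystals give lower bounds. If $d-2\le s<d$, $s>0$, and $\Lambda\subset\R^d$ is a lattice of covolume one, then
\begin{equation}\label{eq:lattice}
\cLO(s,d)\ge-\zeta_\Lambda(s),
\end{equation}
where $\zeta_\Lambda$ is the analytic continuation of $\frac12\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}$; see \cite{CP17,LLS19}.

\subsection{The Planar Electron Gas}

The case $(s,d)=(1,2)$ describes electrons confined to a plane, as in quantum dots and quantum Hall systems. Lieb, Solovej, and Yngvason \cite{LSY95} proved \eqref{eq:LO} in this case with $C=192\sqrt{2\pi}\approx481$. Benguria, Gallegos, and Tu\v sek \cite{BGT12} lowered the coefficient to about $5.9$, at the price of an additional term involving the gradient of $\rho$. In the other direction, the triangular lattice has $-\zeta_\Lambda(1)=1.96051\ldots$ \cite{BM77}. R\"as\"anen, Pittalis, Capelle, and Proetto \cite{RPCP09} conjectured that the optimal constant is $1.96$, the value for the uniform electron gas at low density. Our first result confirms this number. Below, $I_\nu$ and $K_\nu$ are the modified Bessel functions.

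\begin{theorem}\label{thm:plane}
For $(s,d)=(1,2)$, inequality \eqref{eq:LO} holds with
$$
C=\frac1{\sqrt\pi}\int_0^\infty\Big(\frac4{r^2}-\frac1{I_1(r)^2}\Big)\,dr\approx1.9618 .
$$
In particular,
$$
1.9605<\cLO(1,2)<1.962 .
$$
\end{theorem}

The two bounds differ by less than $0.08\%$. We do not prove the exact form of the conjecture, that $\cLO(1,2)$ \emph{equals} the constant of the uniform electron gas. Theorem \ref{thm:plane} is proved in Section \ref{sec:plane}, without computer assistance.

\subsection{Ion-sphere Bounds for Yukawa and Riesz Kernels}

Let $L=-\Delta+1$. Denote by $Y(x)=k(|x|)$ the Yukawa kernel, so that $LY=\delta_0$, and by $h(|x|)$ the radial solution of $Lf=0$ with $h(0)=1$:
$$
k(r)=(2\pi)^{-d/2}r^{1-d/2}K_{d/2-1}(r),\qquad h(r)=\Gamma(d/2)(2/r)^{d/2-1}I_{d/2-1}(r).
$$
Let $V(r)$ and $a(r)=V'(r)$ be the volume and the surface area of a ball of radius $r$, and put
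\begin{equation}\label{eq:radial}
H:=\frac kh,\qquad M:=-\frac{k'}{h'},\qquad J:=ah',\qquad \alpha:=\frac VJ .
\end{equation}
The \emph{ion-sphere energy} at density $\rho>0$ is $-\ve(\rho)$, where
\begin{equation}\label{eq:eps}
\ve(\rho):=\frac12\big(\rho-M(R)\big),\qquad V(R)=\frac1\rho ;
\end{equation}
we set $\ve(0)=0$. For uniform Yukawa systems this expression is familiar in plasma physics, where it goes back to Rosenfeld; see \cite{KKIT14}. We show that its local version is a lower bound for every density, with no gradient correction.

\begin{theorem}\label{thm:yukawa}
Let $d\ge2$. Every random configuration $X$ with density $\rho$ satisfies
\begin{equation}\label{eq:yukawa}
D_Y(\rho)\le \E E_Y(X)+\int_{\R^d}\rho\,\ve(\rho).
\end{equation}
\end{theorem}

The proof is in Section \ref{sec:yukawa}. Superposing dilates of $Y$ gives the next result, proved in Section \ref{sec:riesz}.

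\begin{theorem}\label{thm:riesz}
Let $d\ge2$.

\noindent\textup{(i)} For $d-2<s<d$, with $\gamma_{s,d}:=\int_0^\infty r^{s-1}k(r)\,dr$,
\begin{equation}\label{eq:Csd}
\cLO(s,d)\le C_{s,d}:=\frac{d\,V(1)^{s/d-1}}{2s\,\gamma_{s,d}}\int_0^\infty\big(1-\alpha(r)^2\big)\,r^{s-d-1}\,dr .
\end{equation}

\noindent\textup{(ii)} For $d\ge3$, we have $\cLO(d-2,d)\le\frac{d^2}{2(d+2)}V(1)^{1-2/d}$.
\end{theorem}

For $(s,d)=(1,3)$, part (ii) gives $1.4507\ldots$, while \eqref{eq:lattice} gives $1.4442\ldots$. The former is the constant that Lieb and Narnhofer \cite{LN75} found for a uniform background. For general densities the upper bound went from $8.52$ \cite{Lie79} to $1.68$ \cite{LO81} and eventually to $1.58$ \cite{LLS22}, and the recent preprint \cite{Ion26} shows that $\cLO(1,3)$ lies below the Lieb--Narnhofer value. This one case of Theorem \ref{thm:riesz} is therefore not new. We know the main statement of \cite{Ion26} but not its proof, and have not compared the methods. To our knowledge, Theorems \ref{thm:plane} and \ref{thm:yukawa} and the other cases of Theorem \ref{thm:riesz} are new.

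\subsection{Harmonic Balls and an Inequality of Suita Type}

Our starting point is the work of Bilyk, Kryvonos, Matzke, and Saff \cite{BKMS26} on greedy sequences. They remove a ball around each point from the uniform measure on the sphere, and use the mean value inequality on these balls to compare an averaged potential with the discrete energy. For the Green kernel they obtain the necessary separation from harmonic balls, defined by partial balayage \cite{GR18}. We combine these two devices: we remove harmonic balls from a \emph{nonuniform} background, so that the mean value inequality remains available however irregular the density is.

The idea of smearing point charges is due to Onsager \cite{Ons39}, and it is applied with radial smearings in \cite{LN75,LO81,LLS22}. Screening regions defined by obstacle problems appear in \cite{LRY19}. Neutral cells adapted to a slowly varying density underlie the heuristic model of \cite{SPK00}.

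The difficulty is that a harmonic ball has no explicit shape. We handle it with an inequality that holds for all shapes. Throughout,
$$
\langle f,g\rangle:=\int_{\R^d}(\nabla f\cdot\nabla g+fg),\qquad \|f\|^2:=\langle f,f\rangle,\qquad Y_x:=Y(\cdot-x),
$$
with a sum over components for vector fields. For a bounded open set $\Omega$ and $x\in\Omega$, define
\begin{align*}
\cH(\Omega,x)&:=\min\big\{\|f\|^2:\ f\in H^1(\R^d),\ f\ge Y_x\text{ a.e. outside }\Omega\big\},\\
\cM(\Omega,x)&:=\min\big\{\|F\|^2:\ F\in H^1(\R^d;\R^d),\ F=-\nabla Y_x\text{ a.e. outside }\Omega\big\}.
\end{align*}
These are the energies of the charges induced on the complement of $\Omega$ by a unit charge at $x$ and by $d$ orthogonal unit dipoles at $x$. Both lie in $(0,\infty)$, and for the ball $B(x,R)$ they equal $H(R)$ and $M(R)$. The function $\Phi:=M\circ H^{-1}$ is increasing and convex on $(0,\infty)$ by Lemma \ref{lem:bessel}.

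\begin{theorem}\label{thm:suita}
Let $d\ge2$. For every bounded open $\Omega\subset\R^d$ and every $x\in\Omega$,
$$
\cM(\Omega,x)\ge\Phi\big(\cH(\Omega,x)\big).
$$
\end{theorem}

The analogous statement for the Laplacian in the plane compares the Bergman kernel with the logarithmic capacity. It was conjectured by Suita \cite{Sui72} and proved by B\l ocki \cite{Blo13}. Our proof is a real-variable calibration. It uses the null Lagrangian from Lin's proof that $x/|x|$ minimizes the Dirichlet energy \cite{Lin87}.

Section \ref{sec:balls} develops the properties of harmonic balls, assuming Theorem \ref{thm:suita}. Sections \ref{sec:yukawa} and \ref{sec:riesz} deduce the energy bounds. Section \ref{sec:suita}, which is independent of Sections \ref{sec:balls}--\ref{sec:riesz}, proves Theorem \ref{thm:suita}. The facts we need about the functions \eqref{eq:radial} are collected in Appendix \ref{app}.

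\section{Harmonic Balls in a Nonuniform Background}\label{sec:balls}

A \emph{background} is a Lipschitz function $\eta$ on $\R^d$ such that $\eta\ge c_0$ for a constant $c_0>0$, with equality outside a compact set. We write $c_1=\max\eta$.

\subsection{Existence and Comparison}

\begin{lemma}\label{lem:exist}
Let $\eta$ be a background, $x\in\R^d$ and $t>0$. There is a unique $w=w_{x,t}\in H^1\cap C^1(\R^d)$ such that
\begin{equation}\label{eq:obstacle}
u:=tY_x-w\ge0,\qquad Lw=\mu:=\eta\one_\Omega,\qquad\text{where }\ \Omega=\Omega_{x,t}:=\{u>0\}\ni x .
\end{equation}
It satisfies $w=Y*\mu$ and $0\le w\le c_1$. Moreover:

\noindent\textup{(i)} $u$ is nondecreasing in $t$ and nonincreasing in $\eta$.

\noindent\textup{(ii)} If $t<t'$, then $\Omega_{x',t}\subset\Omega_{x,t'}$ for all $x'$ sufficiently close to $x$.
\end{lemma}

We call $\Omega_{x,t}$ the \emph{harmonic ball} with center $x$ and charge $t$. The inequality $Y*\mu\le tY_x$, with equality outside $\Omega$, is its mean value inequality.

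\begin{proof}
The functional $\frac12\|w\|^2+\int\eta\,(tY_x-w)_+$ on $H^1$ is convex, coercive, lower semicontinuous and finite at $0$. Let $w$ be a minimizer. Comparing $w$ with $w\pm\delta\varphi$ for test functions $\varphi\ge0$ shows that $\mu:=Lw$ satisfies $0\le\mu\le\eta$. Hence $w=Y*\mu$ lies in $C^1\cap W^{2,2}_{\rm loc}$, and $0\le w\le c_1$ because $\int Y=1$. Variations supported in the open sets $\{u>0\}$ and $\{u<0\}$ give $\mu=\eta$ on the first and $\mu=0$ on the second.

The negative part $u_-$ belongs to $H^1$ and vanishes near $x$. Away from $x$ we have $Lu=-\mu$, and testing this equation with $u_-$ gives $\|u_-\|=0$. Finally, $Lu=0$ a.e. on $\{u=0\}$, since $u\in W^{2,2}_{\rm loc}$ away from $x$. This proves \eqref{eq:obstacle}.

Let $\tilde u,\tilde\mu$ satisfy \eqref{eq:obstacle} with the same center, a charge $\tilde t\le t$ and a background $\tilde\eta\ge\eta$. Then $\psi=(\tilde u-u)_+\in H^1$. Indeed, either the poles cancel or $\psi$ vanishes near $x$. Where $\psi>0$ we have $\tilde u>0$, so $L(\tilde u-u)=\mu-\tilde\eta\le0$. Testing with $\psi$ gives $\psi=0$. This proves (i) and uniqueness.

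For (ii), choose $r$ so small that $(t'-t)k(r)>c_1$. Then $B(x,r)\subset\Omega_{x,t'}$, and $u_{x,t'}>tk(r)$ on $\partial B(x,r)$. Since $u_{x',t}\le tY_{x'}$, we get $u_{x',t}<u_{x,t'}$ on this sphere when $x'$ is close to $x$. The preceding argument, applied outside $B(x,r)$, gives $u_{x',t}\le u_{x,t'}$ there.
\end{proof}

Define the potential at the center and the energy of the harmonic ball by
\begin{equation}\label{eq:ve}
v(x,t):=w(x),\qquad e(x,t):=\frac12\|w\|^2+\int\eta u=t\,w(x)-\frac12\|w\|^2 .
\end{equation}
The last equality holds because $\int\eta u=\int\mu u=tw(x)-\|w\|^2$.

\subsection{Constant Backgrounds}

Let $\eta\equiv c$, and define $r$ by $t=cJ(r)$. Then $\Omega_{x,t}=B(x,r)$, and in this ball
$$
w(y)=c\big(1+a(r)k'(r)\,h(|y-x|)\big).
$$
Indeed, by \eqref{eq:wronski} this function agrees with $tY_x$ to first order on $\partial B(x,r)$, and the radial derivative of $u$ at distance $\varrho<r$ is $t\,h'(\varrho)(M(r)-M(\varrho))<0$. Write $v_c(t)$ and $e_c(t)$ for the quantities \eqref{eq:ve} in this case, and let a dot denote $\partial_t$. Since $v_c=c(1+ak')$, we have $dv_c/dr=cak$, while $dt/dr=cah$. Therefore
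\begin{equation}\label{eq:model}
v_c=c-tM(r),\qquad \dot v_c=H(r),\qquad v_c+t\,\Phi(\dot v_c)=c,\qquad v_c(0+)=0 .
\end{equation}
Now take $t=1$ and call the radius $R$, so that $c=1/J(R)$. As $\int_{B(0,R)}h=J(R)$, we find $\|w\|^2=\int\mu w=c^2V(R)-M(R)$. Hence $e_c(1)=c-\frac12M(R)-\frac12c^2V(R)$, which gives
\begin{equation}\label{eq:ion}
\rho\,e_c(1)+\frac12(\rho-c)^2=\rho\,\ve(\rho)\qquad\text{for }\ \rho=\frac1{V(R)},\quad c=\frac1{J(R)} .
\end{equation}

For a general background, Lemma \ref{lem:exist}(i) places $\Omega_{x,t}$ between the round balls belonging to the constants $c_1$ and $c_0$. It also gives $0\le v(x,t)\le v_{c_1}(t)$, so $v(x,0+)=0$. If $t$ stays bounded and $|x|$ is large, then by uniqueness $w_{x,t}$ is the solution for the constant $c_0$.

\subsection{Dependence on the Charge}

Let unprimed and primed objects correspond to $(x,t)$ and $(x',t')$, in the same background. From $\int\eta u'\ge\int\mu u'=t'w(x')-\langle w,w'\rangle$ and \eqref{eq:ve} we obtain
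\begin{equation}\label{eq:convex}
e(x',t')\ge e(x,t)+t'w(x')-t\,w(x)+\frac12\|w'-w\|^2 .
\end{equation}
Since $|w|\le c_1$ and $|\nabla w|\le c_1\|\nabla Y\|_{L^1}$, it follows that $e$ is locally Lipschitz. Taking $x'=x$ shows that $e(x,\cdot)$ is convex with subgradient $v(x,\cdot)$. As $0\le e\le tv$,
\begin{equation}\label{eq:eint}
e(x,1)=\int_0^1v(x,t)\,dt .
\end{equation}

\begin{lemma}\label{lem:charge}
The function $v(x,\cdot)$ is concave, and its right derivative is
$$
\dot v(x,t)=\lim_{t'\downarrow t}\cH(\Omega_{x,t'},x).
$$
\end{lemma}

\begin{proof}
Fix $x$. Both claims follow once we show that, for $t<t'$,
\begin{equation}\label{eq:slopes}
\cH(\Omega',x)\le\frac{v(x,t')-v(x,t)}{t'-t}\le\cH(\Omega,x).
\end{equation}
Put $\sigma=(\mu'-\mu)/(t'-t)$ and $z=Y*\sigma$, so that the middle term is $z(x)$. By Lemma \ref{lem:exist}, $\sigma\ge0$ and $\sigma=0$ on $\Omega$. Also $Y_x-z=(u'-u)/(t'-t)$ is nonnegative and vanishes outside $\Omega'$. Hence
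$$
\cH(\Omega',x)\le\|z\|^2=\int\sigma z\le\int\sigma Y_x=z(x).
$$
Let $f$ attain $\cH(\Omega,x)$. Outside $\Omega$ we have $f\ge Y_x\ge z$, so $f+\delta(f-z)$ is admissible for every $\delta>0$. This forces $\langle f,f-z\rangle\ge0$, and therefore
$$
z(x)=\int\sigma Y_x\le\int\sigma f=\langle z,f\rangle\le\|f\|^2 .
$$
This proves \eqref{eq:slopes}.
\end{proof}

In particular $v=\partial_te$, so $v$ and $\dot v$ are Borel functions of $(x,t)$.

\subsection{The Effective Background}

Guided by \eqref{eq:model}, we define the \emph{effective background}
\begin{equation}\label{eq:effective}
\eta_t(x):=v(x,t)+t\,\Phi\big(\dot v(x,t)\big).
\end{equation}
The map $\eta\mapsto\eta_t$ fixes constants. It also preserves order: when $\eta$ increases, $w$ increases and the harmonic balls shrink, so $v$ and $\dot v$ both increase. In particular $c_0\le\eta_t\le c_1$. Moreover $\eta_t=c_0$ outside a compact set. The next proposition says that this map behaves like an averaging operator.

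\begin{proposition}\label{prop:major}
For every background $\eta$, every $t>0$ and every $c\ge c_0$,
$$
\int_{\{\eta>c\}}(\eta_t-\eta)\le0 .
$$
\end{proposition}

\begin{proof}
We first prove that
\begin{equation}\label{eq:mass}
\int_{\R^d}(\eta_t-\eta)\le0 .
\end{equation}
Fix $t$, let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis, and set
$$
\Delta_\delta f(x)=\delta^{-2}\sum_{j=1}^d\big(f(x+\delta\mathbf e_j)+f(x-\delta\mathbf e_j)-2f(x)\big).
$$
For fixed $x$, write $w=w_{x,t}$, and let $F^\delta$ be the vector field with components $(w_{x+\delta\mathbf e_j,t}-w)/(t\delta)$. Summing \eqref{eq:convex} over $x'=x\pm\delta\mathbf e_j$ gives
\begin{equation}\label{eq:second}
\Delta_\delta e(x,t)\ge t\,\Delta_\delta w(x)+\frac{t^2}2\big(\|F^\delta\|^2+\|F^{-\delta}\|^2\big).
\end{equation}

We have $\Delta w=w-\eta$ in a ball about $x$ whose radius does not depend on $x$, and the right side is uniformly Lipschitz. By interior Schauder estimates, $\Delta_\delta w(x)$ is bounded uniformly in $x$ and in small $\delta$, and it tends to $v(x,t)-\eta(x)$ as $\delta\to0$.

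Next let $t'>t$. By Lemma \ref{lem:exist}(ii), for small $|\delta|$ we have $F^\delta_j=(Y_{x+\delta\mathbf e_j}-Y_x)/\delta$ outside $\Omega_{x,t'}$. Thus every weak $H^1$ limit point of $F^\delta$ as $\delta\to0$ equals $-\nabla Y_x$ a.e. outside $\Omega_{x,t'}$. By weak lower semicontinuity and Theorem \ref{thm:suita},
$$
\liminf_{\delta\to0}\|F^\delta\|^2\ge\cM(\Omega_{x,t'},x)\ge\Phi\big(\cH(\Omega_{x,t'},x)\big).
$$
Letting $t'\downarrow t$, we deduce from Lemma \ref{lem:charge} and \eqref{eq:second} that
$$
\liminf_{\delta\to0}\Delta_\delta e(x,t)\ge t\big(\eta_t(x)-\eta(x)\big).
$$
The function $e(\cdot,t)$ is constant outside a compact set, so $\Delta_\delta e$ has integral zero over a large fixed ball. It is uniformly bounded below by \eqref{eq:second}. Fatou's lemma now gives \eqref{eq:mass}.

We finish with the truncation argument of Crandall and Tartar \cite{CT80}. The function $\eta^c=\max(\eta,c)$ is a background, and $(\eta^c)_t\ge\max(\eta_t,c)$ by order preservation. Applying \eqref{eq:mass} to $\eta^c$, we get
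$$
\int_{\{\eta>c\}}(\eta_t-c)\le\int_{\R^d}\big((\eta^c)_t-c\big)\le\int_{\R^d}(\eta^c-c)=\int_{\{\eta>c\}}(\eta-c),
$$
which is the claim.
\end{proof}

It remains to bound $e$ in terms of the effective backgrounds. For $c>0$ and $0<t<1$, define $r<R$ by $cJ(r)=t$ and $cJ(R)=1$, and set
$$
\omega_c(t):=\frac{h'(r)}{a(r)h(r)}\big(V(R)-V(r)\big).
$$

\begin{lemma}\label{lem:weight}
\textup{(i)} We have $\int_0^1\omega_c\le1$. For every background $\eta$, every $x\in\R^d$ and every $c>0$,
$$
e(x,1)\le e_c(1)+\int_0^1\omega_c(t)\big(\eta_t(x)-c\big)\,dt .
$$

\noindent\textup{(ii)} For fixed $t\in(0,1)$, the ratio $\omega_c(t)/V(R)$ is a smooth nondecreasing function of $c$.
\end{lemma}

\begin{proof}
(i) Let $\xi(t)=v(x,t)-v_c(t)$. This function is locally Lipschitz on $(0,1]$, and $\xi(0+)=0$. By \eqref{eq:model}, \eqref{eq:effective} and Lemma \ref{lem:bessel}(i),
$$
\eta_t(x)-c\ge\xi+t\,\frac{h(r)^2}{h'(r)^2}\,\dot\xi .
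$$
Put $y(t)=\omega_c(t)\,t\,h(r)^2/h'(r)^2=c\,h(r)\big(V(R)-V(r)\big)$. Then $y$ is bounded and nonnegative, and $y(1)=0$. Since $dt/dr=cah$, we have $\dot y=\omega_c-1$. Hence $\int_0^1\omega_c=1-y(0+)\le1$, and
$$
\omega_c\,\big(\eta_t(x)-c\big)\ge\omega_c\,\xi+y\dot\xi=\xi+\frac d{dt}(y\xi)\qquad\text{for a.e. }t.
$$
Integrate over $(0,1)$ and use \eqref{eq:eint}.

(ii) We have
$$
\frac{\omega_c(t)}{V(R)}=\frac{h'(r)}{a(r)h(r)}\Big(1-\frac{r^d}{R^d}\Big).
$$
When $c$ increases, both $r$ and $R$ decrease. The first factor then increases, by Lemma \ref{lem:bessel}(ii). By the same lemma, $\log J$ is an increasing convex function of the logarithm of the radius. Its increment over $[\log r,\log R]$ is fixed, equal to $\log(1/t)$, so this interval gets longer as it moves to the left. Thus the second factor increases too.
\end{proof}

\section{Proof of Theorem \ref{thm:yukawa}}\label{sec:yukawa}

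In this section the number of points may be any bounded random variable.

\subsection{Proof of Theorem \ref{thm:yukawa} for Smooth Compactly Supported Densities}

Fix $\delta>0$. Define $R(x)$ by $1/V(R(x))=\rho(x)+\delta$, and take the background
$$
\eta(x):=\frac1{J(R(x))}.
$$
Its minimum $c_0$ is attained exactly where $\rho=0$, and $c_0\le\delta$ because $J\ge V$. Put $\nu=\eta-c_0$, so that $\nu$ has compact support and $0\le\nu\le\eta$.

Around each point $x_i$ take the harmonic ball of charge $1$, with associated functions $w_i,u_i,\mu_i$. Two applications of the mean value inequality give
$$
\langle w_i,w_j\rangle=\int\mu_iw_j\le\int\mu_iY_{x_j}=w_i(x_j)\le Y(x_i-x_j).
$$
Expanding $\|\sum_iw_i-Y*\nu\|^2\ge0$, we obtain
$$
E_Y(X)\ge\sum_i\Big(\int\nu w_i-\frac12\|w_i\|^2\Big)-D_Y(\nu)
\ge\sum_i\Big((Y*\nu)(x_i)-e(x_i,1)\Big)-D_Y(\nu).
$$
The second step uses $w_i=Y_{x_i}-u_i$ and $\int\nu u_i\le\int\eta u_i$. Now take expectations. Since $\int Y=1$,
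\begin{equation}\label{eq:onsager}
D_Y(\rho)-\E E_Y(X)\le\int\rho\,e(\cdot,1)+D_Y(\rho-\nu)\le\int\rho\,e(\cdot,1)+\frac12\int(\rho-\nu)^2 .
\end{equation}

Apply Lemma \ref{lem:weight}(i) at each $x$ with $c=\eta(x)$. As $\eta_t$ is uniformly bounded and $\int_0^1\omega_c\le1$, Fubini's theorem gives
\begin{equation}\label{eq:linear}
\int\rho\,e(\cdot,1)\le\int\rho(x)\,e_{\eta(x)}(1)\,dx+\int_0^1\!\!\int\psi_t(\eta)\,(\eta_t-\eta)\,dx\,dt ,
\end{equation}
where
$$
\psi_t(c):=\big(1-\delta V(R)\big)\,\frac{\omega_c(t)}{V(R)},\qquad J(R)=\frac1c,\quad c\ge c_0 .
$$
By Lemma \ref{lem:weight}(ii), $\psi_t$ is a product of two smooth, nonnegative, nondecreasing functions, and $\psi_t(c_0)=0$. Proposition \ref{prop:major} therefore yields
$$
\int\psi_t(\eta)\,(\eta_t-\eta)\,dx=\int_{c_0}^{c_1}\psi_t'(c)\int_{\{\eta>c\}}(\eta_t-\eta)\,dx\,dc\le0 .
$$
Combining this with \eqref{eq:onsager} and \eqref{eq:linear},
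$$
D_Y(\rho)-\E E_Y(X)\le\int_{\{\rho>0\}}\Big(\rho\,e_{\eta}(1)+\frac12(\rho-\eta+c_0)^2\Big).
$$
As $\delta\to0$ the integrand stays bounded, because $0\le e_c(1)\le c$ and $\eta\le\rho+\delta$. By \eqref{eq:ion} it converges pointwise to $\rho\,\ve(\rho)$. This proves \eqref{eq:yukawa}. \qed

\subsection{Proof of Theorem \ref{thm:yukawa} for General Densities}

Let $\varphi_j$ be a sequence of standard mollifiers. Discard the points of $X$ outside $B(0,j)$, and translate the others by one common random vector, independent of $X$, with density $\varphi_j$. Neither operation increases $E_Y$. The new density $\rho_j=(\rho\one_{B(0,j)})*\varphi_j$ is smooth and compactly supported.

By Lemma \ref{lem:bessel}(iv), the function $\rho\mapsto\rho\,\ve(\rho)$ is increasing and convex. The previous case and Jensen's inequality thus give
$$
D_Y(\rho_j)\le\E E_Y(X)+\int\rho\,\ve(\rho).
$$
Along a subsequence $\rho_j\to\rho$ a.e., and Fatou's lemma completes the proof. \qed

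\section{Proofs of Theorems \ref{thm:riesz} and \ref{thm:plane}}\label{sec:riesz}

For $m>0$, apply Theorem \ref{thm:yukawa} to the dilated configuration $mX$. With $Y^m(x)=k(m|x|)$, this gives
\begin{equation}\label{eq:scaled}
D_{Y^m}(\rho)\le\E E_{Y^m}(X)+\int\rho\,\ve(m^{-d}\rho).
\end{equation}

\subsection{Proof of Theorem \ref{thm:riesz} for $d-2<s<d$}

In this range $\gamma_{s,d}$ is finite, and
$$
|x|^{-s}=\frac1{\gamma_{s,d}}\int_0^\infty m^{s-1}Y^m(x)\,dm .
$$
Integrate \eqref{eq:scaled} against $m^{s-1}dm/\gamma_{s,d}$. All terms are nonnegative, so Tonelli's theorem gives \eqref{eq:LO} with
$$
C=\frac1{\gamma_{s,d}}\int_0^\infty m^{s-1}\ve(m^{-d})\,dm=\frac1{s\,\gamma_{s,d}}\int_0^\infty\rho^{-s/d}\,\ve'(\rho)\,d\rho .
$$
Substitute $\rho=1/V(r)$ and use $\ve'(\rho)=\frac12(1-\alpha(r)^2)$ from Lemma \ref{lem:bessel}(iv). The result is $C=C_{s,d}$, which is finite by Lemma \ref{lem:bessel}(iii). \qed

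\subsection{Proof of Theorem \ref{thm:riesz} for $s=d-2$}

The kernel $m^{d-2}Y^m$ is that of $(-\Delta+m^2)^{-1}$. As $m\downarrow0$, it increases to $|x|^{2-d}/\big(d(d-2)V(1)\big)$. By Lemma \ref{lem:bessel}(iii) and (iv),
$$
\ve'(\rho)\le\frac{(V(1)\rho)^{-2/d}}{2(d+2)},\qquad\text{so that}\qquad
m^{d-2}\ve(m^{-d}\rho)\le\frac{d\,V(1)^{-2/d}}{2(d+2)(d-2)}\,\rho^{1-2/d}.
$$
Multiply \eqref{eq:scaled} by $d(d-2)V(1)m^{d-2}$ and let $m\downarrow0$. \qed

\subsection{Proof of Theorem \ref{thm:plane}}\label{sec:plane}

For $d=2$ we have $V(1)=\pi$, $\alpha(r)=r/(2I_1(r))$ and $\gamma_{1,2}=\frac1{2\pi}\int_0^\infty K_0=\frac14$. Thus
$$
C_{1,2}=\frac4{\sqrt\pi}\int_0^\infty f(r)\,dr,\qquad f(r):=\frac{1-\alpha(r)^2}{r^2}=\frac1{r^2}-\frac1{4I_1(r)^2},
$$
which is the stated constant. The lower bound is \eqref{eq:lattice} for the triangular lattice, so it remains to check that $C_{1,2}<1.962$.

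By Poisson summation, the trapezoidal rule overestimates the integral of a Gaussian:
$$
\int_0^\infty e^{-\tau r^2}dr\le\kappa\Big(\frac12+\sum_{j\ge1}e^{-\tau\kappa^2j^2}\Big),\qquad\tau,\kappa>0 .
$$
By Lemma \ref{lem:bessel}(iii), $f$ is a positive mixture of such Gaussians, and $f(0)=\frac14$. Taking $\kappa=\frac32$, we get
$$
\int_0^\infty f\le\frac3{16}+\frac{\pi^2}9-\frac38\sum_{j\ge1}I_1(3j/2)^{-2}.
$$
The power series of $I_1$ gives
$$
I_1(1.5)<0.9817,\qquad I_1(3)<3.954,\qquad I_1(4.5)<15.39,\qquad I_1(6)<61.35 ,
$$
so the last sum exceeds $1.106$. Hence $\int_0^\infty f<0.86938$, and $C_{1,2}<2.25676\cdot0.86938<1.962$. \qed

\section{Proof of Theorem \ref{thm:suita}}\label{sec:suita}

Take $x=0$, and choose $R$ with $H(R)=\cH(\Omega,0)$. We must show that $\cM(\Omega,0)\ge M(R)$. Given a competitor $F$ for $\cM$, we will build a competitor for $\cH$ from the function $|\nabla Y+F|$, and compare the two energies pointwise up to a divergence. In this section $n=d-1\ge1$.

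\subsection{The Radial Profiles}

On $(0,R]$ define
$$
G:=k-H(R)h,\qquad\chi:=k+M(R)h,\qquad\phi:=-\chi'=\big(M-M(R)\big)h' .
$$
The functions $G$ and $\phi$ are positive on $(0,R)$ and vanish at $R$, while $\chi>0$. They satisfy
\begin{equation}\label{eq:odes}
(r^nG')'=r^nG,\qquad(r^n\phi)'=-r^n\chi,\qquad(r^n\phi')'=r^n\Big(1+\frac n{r^2}\Big)\phi .
\end{equation}
Both $G'$ and $\phi'$ are negative on $(0,R]$, and $\phi$ maps $(0,R]$ onto $[0,\infty)$. Put $\lambda:=\phi'(R)^2/G'(R)^2$.

The function $r^n(\phi'G-\phi G')$ has derivative $nr^{n-2}\phi G>0$ and vanishes at $R$, so it is negative on $(0,R)$. Hence $\phi/G$ decreases to its limit $\sqrt\lambda$ at $R$, and $G'/\phi'\le G/\phi\le\lambda^{-1/2}$. It follows that
$$
\Theta:=G\circ\phi^{-1}
$$
is Lipschitz on $[0,\infty)$, with $\Theta(0)=0$. It also follows that $q:=\phi^2-\lambda G^2$ satisfies $0<q<\phi^2$ on $(0,R)$, with $q/\phi^2$ decreasing. Now define
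$$
A:=\phi'^2-\lambda G'^2,\qquad
\ell(r):=r^{-n}\int_r^R\varrho^nq\,d\varrho,\qquad
p(r):=2r^{2-2n}\int_r^R\varrho^{2n-2}\Big(\frac{\phi^2}\varrho+\ell\Big)d\varrho ,
$$
and set $b:=\phi^2+(n-1)p$ and $\tau:=b/r+\ell$. Differentiating, we find
\begin{equation}\label{eq:lp}
\ell'=-q-\frac{n\ell}r,\qquad p'=-2\tau .
\end{equation}

\begin{lemma}\label{lem:profiles}
On $(0,R)$,
\begin{equation}\label{eq:profiles}
A=\frac{nb}{r^2}+\frac{2n\ell}r+q\qquad\text{and}\qquad\frac{\ell^2}q\le p\le\phi^2 .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq:odes} and the definitions,
\begin{align*}
\big(r^{2n}(A-q)\big)'&=2n\,r^{2n-2}\big(\phi\phi'-rq\big),\\
\big(n\,r^{2n-2}b\big)'&=2n\,r^{2n-2}\big(\phi\phi'-(n-1)\ell\big),\\
\big(2n\,r^{2n-1}\ell\big)'&=2n\,r^{2n-2}\big((n-1)\ell-rq\big).
\end{align*}
The first right-hand side is the sum of the other two, and $A,q,b,\ell$ all vanish at $R$. This proves the identity.

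Since $r^n\phi$ is decreasing and $q\le\phi^2$, we have $\ell(r)\le\phi(r)\int_r^R\phi\le\phi(r)\chi(r)$. Using $\phi'=-\chi-n\phi/r$, we get
$$
-\big(r^{2n-2}\phi^2\big)'=2r^{2n-2}\Big(\frac{\phi^2}r+\phi\chi\Big)\ge-\big(r^{2n-2}p\big)' .
$$
Integration from $r$ to $R$ gives $p\le\phi^2$.

Finally, $r\phi=r^{1-n}\cdot r^n\phi$ is decreasing, and hence so is $r^2q=(r\phi)^2\,q/\phi^2$. Let $Q=r^n\ell$, so that $Q'=-r^nq$. Then
$$
r^{2n-2}p(r)\ge2\int_r^R\varrho^{2n-2}\ell\,d\varrho=\int_r^R\frac{-(Q^2)'}{\varrho^2q}\,d\varrho\ge\frac{Q(r)^2}{r^2q(r)},
$$
which says that $p\ge\ell^2/q$.
\end{proof}

\subsection{A Pointwise Inequality}

For a vector field $g$, set
$$
\cL(g):=|\nabla g|^2+|g|^2-\lambda\Big(\big|\nabla[\Theta(|g|)]\big|^2+\Theta(|g|)^2\Big).
$$
Where $g\ne0$, write $g(y)=\phi(r(y))\,\theta(y)$ with $r(y)\in(0,R)$ and $|\theta(y)|=1$, and define
$$
Z(g):=p(r)\big(\theta\dv\theta-(\theta\cdot\nabla)\theta\big)+2\ell(r)\,\theta
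=\frac{p(r)}{\phi(r)^2}\big(g\dv g-(g\cdot\nabla)g\big)+\frac{2\ell(r)}{\phi(r)}\,g .
$$
We have $p(R)=p'(R)=\ell(R)=0$ and $\phi'(R)\ne0$, so $p/\phi^2$ and $\ell/\phi$ are smooth on $(0,R]$. For smooth $g$, the second formula therefore extends $Z(g)$ to a locally Lipschitz field that vanishes on $\{g=0\}$.

The model field is $g_0(y)=\phi(|y|)\,y/|y|$ for $0<|y|<R$, and $g_0(y)=0$ for $|y|\ge R$.

\begin{lemma}\label{lem:calibration}
For every smooth field $g$ we have $\cL(g)+\dv Z(g)\ge0$ almost everywhere. For $g=g_0$, equality holds in $0<|y|<R$.
\end{lemma}

\begin{proof}
Both terms vanish a.e. on $\{g=0\}$. Elsewhere,
$$
\cL(g)=A|\nabla r|^2+\phi^2|\nabla\theta|^2+q ,
$$
with all profiles evaluated at $r(y)$. Fix a point, and choose orthonormal coordinates $y_0,\dots,y_n$ in which $\theta$ at that point is the zeroth basis vector. There $\nabla\theta_0=0$, because $|\theta|=1$. For $1\le i,j\le n$ write
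$$
\sigma=\partial_0r,\qquad\xi_j=\partial_jr,\qquad\zeta_j=\partial_0\theta_j,\qquad\partial_i\theta_j=\beta\delta_{ij}+T_{ij}\quad\text{with }\tr T=0 .
$$
Then $\dv\theta=n\beta$, and
$$
\dv\big(\theta\dv\theta-(\theta\cdot\nabla)\theta\big)=(\dv\theta)^2-\sum_{i,j=0}^n\partial_i\theta_j\,\partial_j\theta_i=n(n-1)\beta^2-\tr(T^2).
$$
Using $p'=-2\tau$, we obtain $\cL(g)+\dv Z(g)=S_1+S_2+S_3$, where
\begin{align*}
S_1&=A\sigma^2-2n\tau\sigma\beta+nb\beta^2+2\ell'\sigma+2n\ell\beta+q,\\
S_2&=A|\xi|^2+2\tau\,\xi\cdot\zeta+\phi^2|\zeta|^2,\\
S_3&=\phi^2|T|^2-p\tr(T^2).
\end{align*}

Since $0\le p\le\phi^2$, we have $S_3\ge0$ and $np\le b\le n\phi^2$. By \eqref{eq:lp} and the identity in \eqref{eq:profiles},
$$
S_1=nb\Big(\beta-\frac\sigma r\Big)^2+2n\ell\Big(\beta-\frac\sigma r\Big)(1-\sigma)+q(1-\sigma)^2 .
$$
This is nonnegative, because $n\ell^2\le npq\le bq$. The same identity gives
$$
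A=\frac{n\tau^2}b+q-\frac{n\ell^2}b\ge\frac{n\tau^2}b\ge\frac{\tau^2}{\phi^2},
$$
so $S_2\ge0$.

For $g_0$ we have $\sigma=1$, $\beta=1/r$ and $\xi=\zeta=0$, $T=0$. Hence all three terms vanish.
\end{proof}

\subsection{Comparison of the Energies}

Put $F_0=-\nabla Y-g_0$ and $f_0=Y-\Theta(|g_0|)$. In $B(0,R)$ these equal $M(R)\nabla[h(|y|)]$ and $H(R)h(|y|)$. They belong to $H^1$ and are annihilated by $L$ off the sphere $|y|=R$. By \eqref{eq:wronski}, $G'(R)=-1/(ah)(R)$ and $\phi'(R)=-\chi(R)=-1/(ah')(R)$. Green's formula then gives
\begin{equation}\label{eq:modelnorms}
\|f_0\|^2=a(R)\,k(R)\,|G'(R)|=H(R),\qquad\|F_0\|^2=a(R)\,|k'(R)|\,|\phi'(R)|=M(R).
\end{equation}

Let $F$ be admissible for $\cM(\Omega,0)$. Since $d\ge2$, a point has zero capacity, so $F$ is an $H^1$ limit of admissible fields that agree with $F_0$ near $0$. To prove $\|F\|^2\ge M(R)$, we may therefore assume that $F=F_0$ on a ball $B(0,2\delta)\subset\Omega\cap B(0,R)$. Set
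$$
g=-\nabla Y-F,\qquad f=Y-\Theta(|g|).
$$
Then $g=g_0$ and $f=f_0$ on $B(0,2\delta)$, while $g=0$ and $f=Y$ a.e. outside $\Omega$. In particular, $f$ is admissible for $\cH(\Omega,0)$.

We claim that
\begin{equation}\label{eq:Lcompare}
\int_{|y|>\delta}\cL(g)\ge\int_{|y|>\delta}\cL(g_0).
\end{equation}
Approximate $g$ in $H^1(\{|y|>\delta\})$ by smooth fields $g_j$ of bounded support that agree with $g_0$ near $|y|=\delta$. Lemma \ref{lem:calibration} and the divergence theorem give
$$
\int_{|y|>\delta}\cL(g_j)\ge\int_{|y|=\delta}Z(g_0)\cdot\frac y{|y|}=\int_{|y|>\delta}\cL(g_0),
$$
where the last step uses that $Z(g_0)$ vanishes on $|y|=R$. As $\Theta$ is Lipschitz, $\Theta(|g_j|)$ converges to $\Theta(|g|)$ weakly in $H^1(\{|y|>\delta\})$. Its squared norm enters $\int\cL$ with a negative sign, so $\int\cL(g)\ge\limsup_j\int\cL(g_j)$. This proves \eqref{eq:Lcompare}.

Both $F-F_0$ and $f-f_0$ have compact support in $\R^d\setminus\{0\}$, where $Y$ and $\nabla Y$ are annihilated by $L$. When we expand the squares in \eqref{eq:Lcompare}, the cross terms therefore cancel, and we are left with
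$$
\|F\|^2-\|F_0\|^2\ge\lambda\big(\|f\|^2-\|f_0\|^2\big).
$$
Since $\|f\|^2\ge\cH(\Omega,0)=H(R)$, it follows from \eqref{eq:modelnorms} that $\|F\|^2\ge M(R)$. \qed

\appendix

\section{Properties of the Radial Solutions}\label{app}

The functions $k$ and $h$ are positive, with $k'<0<h'$. They satisfy
\begin{equation}\label{eq:wronski}
(ak')'=ak,\qquad(ah')'=ah,\qquad a\,(kh'-k'h)=1,\qquad(ak')(0+)=-1 .
\end{equation}
In particular $J(r)=\int_{B(0,r)}h\ge V(r)$. Let $j_{\nu,i}$ be the positive zeros of the Bessel function of the first kind of order $\nu$. The classical product formula \cite[\S15.41]{Wat44} gives
\begin{equation}\label{eq:products}
h(r)=\prod_{i\ge1}\Big(1+\frac{r^2}{j_{d/2-1,i}^2}\Big),\qquad
\frac1{\alpha(r)}=\Gamma\Big(\frac d2+1\Big)\Big(\frac2r\Big)^{d/2}I_{d/2}(r)=\prod_{i\ge1}\Big(1+\frac{r^2}{j_{d/2,i}^2}\Big).
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $d\ge2$.

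\noindent\textup{(i)} $H$ and $M$ are decreasing bijections of $(0,\infty)$. The function $\Phi=M\circ H^{-1}$ is increasing and convex, with $\Phi'(H(r))=h(r)^2/h'(r)^2$.

\noindent\textup{(ii)} The function $h'/(ah)$ is decreasing, and $\log J(r)$ is an increasing convex function of $\log r$.

\noindent\textup{(iii)} There is a function $\beta\ge0$ with $\int_0^\infty\beta=\frac1{d+2}$ such that
$$
\frac{1-\alpha(r)^2}{r^2}=\int_0^\infty e^{-\tau r^2}\beta(\tau)\,d\tau .
$$

\noindent\textup{(iv)} With $V(R)=1/\rho$, we have $\ve'(\rho)=\frac12\big(1-\alpha(R)^2\big)$ and $\ve(0+)=0$. The function $\rho\,\ve(\rho)$ is increasing and convex.
\end{lemma}

\begin{proof}
(i) By \eqref{eq:wronski}, $H'=-1/(ah^2)$ and $M'=-1/(ah'^2)$. Both functions tend to $\infty$ at $0$ and to $0$ at $\infty$. The formula for $\Phi'$ follows. Since $h(r)$ is the average of $e^{ry_1}$ over the unit sphere, it is log-convex. Hence $h/h'$ decreases in $r$, and $\Phi'$ is increasing.

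(ii) By \eqref{eq:products}, $h'/(rh)=\sum_i2/(r^2+j_{d/2-1,i}^2)$ is decreasing, and $r/a(r)$ is nonincreasing because $d\ge2$. The second claim holds because $J$ is a power series with nonnegative coefficients.

(iii) By \eqref{eq:products}, $\alpha(r)^2=\E e^{-r^2S}$, where $S$ is a sum of independent exponential random variables. The expansion $1/\alpha=1+\frac{r^2}{2(d+2)}+O(r^4)$ shows that $\E S=\frac1{d+2}$. Take $\beta(\tau)=\mathbb P(S>\tau)$.

(iv) We have $d\rho/dR=-a/V^2$, so $dM/d\rho=V^2/(ah')^2=\alpha^2$. This gives the formula for $\ve'$, and $\ve(0+)=0$ by (i). In particular $\ve$ is nonnegative and increasing. By (iii),
$$
\rho^2\ve'(\rho)=\frac{R^2}{2V(R)^2}\cdot\frac{1-\alpha(R)^2}{R^2}
$$
decreases in $R$, and so increases in $\rho$. Hence $(\rho\ve)''=(\rho^2\ve')'/\rho\ge0$.
\end{proof}

\end{document}
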